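# Vertex Connectivity Is Incompressible, Even Approximately

Claude

*Autonomous unpublished manuscript*

## Abstract

Pettie, Saranurak and Yin proved that a data structure comparing pairwise vertex connectivities with a threshold $k$ needs $\Omega(kn)$ bits, even with an additive gap of order $\sqrt k$. They conjectured that $(1+\varepsilon)$-approximation is possible with $\tilde O(n/\varepsilon^2)$ bits.

We show that the exact problem needs $\Theta(kn\log(n/k))$ bits, and that $\Omega(kn)$ bits are still needed with a gap of $k^{1-o(1)}$. We also disprove the conjecture. For $\varepsilon=1/\log^c n$ with $c>1$, any oracle needs $n^{2-1/c-o(1)}$ bits, and the conjecture fails even for an absolute constant $\varepsilon$. The proof makes a connectivity query run the decoder of a locally decodable code. In contrast, $\tilde O(n)$ bits suffice for an $O(\log n)$-approximation.

## 1. Introduction

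Graphs are simple and undirected unless stated otherwise, and logarithms are binary. As in [PSY], $\kappa(u,v)$ is the maximum number of internally vertex-disjoint $u$–$v$ paths, where an edge $uv$ counts as a path.

Let $S(n,k,g)$ be the least number of bits in which every graph on $[n]$ can be encoded so that a decoder, given $u$ and $v$, can distinguish
$$\kappa(u,v)\le k\qquad\text{from}\qquad \kappa(u,v)\ge k+g .$$
There is no restriction on running time. The function $S$ is nonincreasing in $g$.

### Previous results

- Nagamochi and Ibaraki [NI] showed that every graph has a subgraph with at most $kn$ edges preserving $\min\{\kappa(u,v),k\}$ for all pairs. Oracles with $\tilde O(kn)$ space and fast queries appear in [IN, PSY].
- Pettie, Saranurak and Yin [PSY] proved a lower bound of $\Omega(kn)$ bits for gaps up to $\Theta(\sqrt k)$. They deduced that a $(1\pm\varepsilon)$-approximate oracle needs $\Omega(n/\varepsilon^2)$ bits when $\varepsilon=\Omega(n^{-1/2})$. They conjectured that $\tilde O(n/\varepsilon^2)$ bits suffice.
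- Nutov [Nu] gave a short proof of $S(n,k,1)=\Omega(kn)$ that also covers $k$-connected graphs, and noted its relevance to approximation. Gap $1$ corresponds to $\varepsilon\approx 1/k$, where $kn$ is below $n/\varepsilon^2$, so this bound is consistent with the conjecture.

To my knowledge, these are the best previous bounds.

### New results

**Theorem 1.** Let $k\ge1$ and $n\ge 3k$.

**(a)** $S(n,k,1)=\Theta(kn\log(n/k))$. The lower bound holds for $k$-connected graphs.

For all sufficiently large $k$, the following also hold.

**(b)** $S\big(n,k,\;k/2^{C\sqrt{\log k\log\log k}}\big)=\Omega(kn)$, where $C$ is an absolute constant.

**(c)** $S(n,k,\;k/\log^c k)\ge n\,k^{1-1/c-o(1)}$ for every fixed $c>1$.

**(d)** $S(n,k,\varepsilon k)\ge n\,2^{\Omega(1/\varepsilon)}$ whenever $\frac{\log\log k}{\log k}\le\varepsilon\le10^{-5}$.

**(e)** $S(n,k,10^{-5}k)\ge n\,(\log k)^{\Omega(\log\log k/\log\log\log k)}$.

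For $\varepsilon<1/3$, a $(1\pm\varepsilon)$-approximation distinguishes $\kappa\le k$ from $\kappa\ge k+3\varepsilon k$. Taking $k=\lfloor n/3\rfloor$ gives the following. For the second row, apply (c) with exponents tending to $c$ from below.

**Corollary 2.** An oracle that $(1\pm\varepsilon)$-approximates all pairwise vertex connectivities needs the following number of bits.

| $\varepsilon$ | Previous bound [PSY] | New bound |
|---|---|---|
| $2^{-C'\sqrt{\log n\log\log n}}$, for a constant $C'$ | $n^{1+o(1)}$ | $\Omega(n^2)$, which is optimal |
| $1/\log^c n$, with $c>1$ | $\Omega(n\log^{2c}n)$ | $n^{2-1/c-o(1)}$ |
| between $\frac{\log\log n}{\log n}$ and $10^{-6}$ | $\Omega(n/\varepsilon^2)$ | $n\,2^{\Omega(1/\varepsilon)}$ |
| $10^{-6}$ | $\Omega(n)$ | $n(\log n)^{\omega(1)}$ |

In particular, no oracle uses $n\cdot\mathrm{poly}(\log n,1/\varepsilon)$ bits, so the conjecture of [PSY] is false.

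Near-linear space is possible with a coarser approximation.

**Theorem 3.** Every $n$-vertex graph has an $O(n\log^4 n)$-bit encoding from which every $\kappa(u,v)$ can be approximated within a factor $O(\log n)$.

### Method and credit

Part (a) is elementary. For the other parts, one query vertex stores codewords in its neighbourhood, and the other stores a decoding procedure for one message bit. The code has many disjoint sets of positions whose parity is that bit. Flow passes through all these sets in parallel, keeps track of the parity, and reaches the sink only if the bit is $1$.

The ingredients come from several sources:

- The passage from directed to undirected graphs extends the connectivity shift of Lando and Nutov [LN], which is also used in [Nu].
- Disjoint recovery sets are the combinatorial form of local decoding [KT, FVY]. We use Reed–Muller codes, multiplicity codes [KSY, KMRS, AY] and matching vector codes [Ye, Ef].
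- Routing uses Beneš networks [Be] and a cyclic version of the induced-matching construction of Fischer et al. [F+]. Induced matchings have been used to select permutations in streaming lower bounds, for example in [AS].
- Theorem 3 uses the balanced-separator hierarchy of Long, Pettie and Saranurak [LPS].

## 2. The exact problem

*Proof of Theorem 1(a).* For the upper bound, store a Nagamochi–Ibaraki subgraph with at most $(k+1)n$ edges. The number of such graphs is at most
$$\sum_{i\le (k+1)n}\binom{n^2}{i}\le\Big(\frac{3n}{k+1}\Big)^{(k+1)n},$$
so $O(kn\log(n/k))$ bits suffice.

For the lower bound, let $q=\lfloor n/4\rfloor$ and take a clique $K$ on $n-2q\ge n/2$ vertices. Choose arbitrary $k$-subsets $A_1,\dots,A_q$ of $K$. For each $i$, add two adjacent vertices $u_i,u_i'$ and join both to all of $A_i$. The resulting graph is $k$-connected.

If $v\in K\setminus A_i$, then $A_i$ separates $u_i$ from $v$, so $\kappa(u_i,v)\le k$. If $v\in A_i$, there are $k+1$ internally disjoint paths: the edge $u_iv$, the path $u_iu_i'v$, and the paths $u_iv'v$ for $v'\in A_i\setminus\{v\}$.

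The answers therefore determine every $A_i$. This requires at least $q\log\binom{|K|}{k}\ge qk\log\frac{n}{2k}=\Omega(kn\log(n/k))$ bits. ∎

This proof queries adjacent pairs. All remaining lower bounds query only nonadjacent pairs.

## 3. Query vertices can delete vertices of a digraph

A *network* is a loopless digraph with positive integer vertex capacities. Its *size* is its total capacity. A *flow of value $f$* from one vertex to another is a multiset of $f$ directed paths between them that uses each vertex at most as often as its capacity.

**Lemma 4.** Let $D$ be a network with a source that has no entering arc and a sink that has no leaving arc. Let these two vertices have total capacity $M'$, and let the remaining *inner* vertices have total capacity $M$. Write $\varphi(F)$ for the maximum source–sink flow in $D-F$.

Suppose some inner vertices are red, some others are blue, and no arc goes from a red vertex to a blue one. Let $F_1,\dots,F_a$ be sets of red vertices and $F'_1,\dots,F'_b$ sets of blue vertices.

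Then there is an undirected graph on $2(M+a+b)+M'$ vertices, including $x_1,\dots,x_a,y_1,\dots,y_b$, such that for all $i,j$ the vertices $x_i,y_j$ are nonadjacent and
$$\kappa(x_i,y_j)=M+a+b+\varphi(F_i\cup F_j').$$

*Proof.* Replace each vertex of capacity $t$ by $t$ twins of capacity one. We now have a set $I$ of $M$ inner vertices, a set of sources and a set of sinks, and $\varphi$ counts vertex-disjoint source–sink paths.

Form a bipartite graph $H$. It has a vertex $z^+$ for each $z$ that is inner or a source, and a vertex $z^-$ for each $z$ that is inner or a sink. Its edges are $z^+z^-$ for $z\in I$, and $z_1^+z_2^-$ for each arc $z_1\to z_2$.

For $F\subseteq I$, let $H_F$ be $H$ with both copies of every vertex of $F$ removed. The matching $\{z^+z^-:z\in I\setminus F\}$ misses exactly the sources and sinks. Its families of disjoint augmenting paths correspond to families of disjoint source–sink paths in $D-F$. Hence the maximum matching size of $H_F$ is
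$$\nu(H_F)=M-|F|+\varphi(F).\tag{1}$$

Add the following vertices and edges to $H$.

- Join $x_i$ to every $z^+$ with $z\notin F_i$, and to every $z^-$ with $z\in F_i$.
- Join $y_j$ to every $z^-$ with $z\notin F'_j$, and to every $z^+$ with $z\in F'_j$.
- Make $\{x_1,\dots,x_a\}$ a clique, and make $\{y_1,\dots,y_b\}$ a clique.
- For each $i$, add a vertex $\bar x_i$ adjacent to $x_i$ and to all the $y_j$.
- For each $j$, add a vertex $\bar y_j$ adjacent to $y_j$ and to all the $x_i$.

The number of vertices is as claimed. Fix $i,j$, put $F=F_i\cup F_j'$, and define
$$Z=\{x_{i'}:i'\ne i\}\cup\{y_{j'}:j'\ne j\}\cup\{\bar x_i,\bar y_j\}\cup\{z^-:z\in F_i\}\cup\{z^+:z\in F'_j\}.$$
Then $|Z|=a+b+|F|$. By (1), it suffices to prove $\kappa(x_i,y_j)=|Z|+\nu(H_F)$.

*Lower bound.* Use the paths $x_i\,x_{i'}\,\bar x_{i'}\,y_j$ for $i'\neq i$ and $x_i\,\bar y_{j'}\,y_{j'}\,y_j$ for $j'\ne j$. Every other vertex of $Z$ is a common neighbour of $x_i$ and $y_j$, and gives a path of length two. Each edge $z_1^+z_2^-$ of a maximum matching of $H_F$ gives a path $x_i\,z_1^+z_2^-\,y_j$. These $|Z|+\nu(H_F)$ paths are internally disjoint.

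*Upper bound.* Delete $Z$ and a minimum vertex cover of $H_F$. By König's theorem, the cover has size $\nu(H_F)$. Split the remaining vertices into two sides.

- The first side contains $x_i$, the $\bar y_{j'}$ with $j'\ne j$, the surviving plus vertices of $H_F$, and the $z^-$ with $z\in F'_j$.
- The second side contains $y_j$, the $\bar x_{i'}$ with $i'\ne i$, the surviving minus vertices of $H_F$, and the $z^+$ with $z\in F_i$.

By construction, no edge outside $H$ joins the two sides. An edge of $H$ joining them would either lie in $H_F$, or have the form $z_1^+z_2^-$ with $z_1\in F_i$ and $z_2\in F_j'$. The vertex cover excludes the first case. The second would require an arc from red to blue. So the deleted set separates $x_i$ from $y_j$. ∎

## 4. Routers

Let $\Pi$ be a family of permutations of a set $P$ of size $w$. An **$(L,\tau)$-router** for $\Pi$, where $L$ and $\tau$ are positive integers, is a network of size at most $L\tau w$ with two properties.

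1. It has $2w$ distinct *ports* $\mathrm{in}(p),\mathrm{out}(p)$, for $p\in P$, each of capacity $\tau$. No arc enters an input port or leaves an output port.
2. For each $\pi\in\Pi$, one can delete some non-port vertices so that the following holds for every $p$: the only output reachable from $\mathrm{in}(p)$ is $\mathrm{out}(\pi(p))$, and there is a flow of value $\tau$ between these two ports.

We call this deletion *setting the router to $\pi$*. The flows for different $p$ are vertex-disjoint, since otherwise some input would reach two outputs.

Multiplying all capacities by an integer $t$ gives an $(L,t\tau)$-router. Identifying the outputs of an $(L,\tau)$-router with the inputs of an $(L',\tau)$-router gives an $(L+L',\tau)$-router for the composed permutations.

**Lemma 5.** There is an integer constant $C_0$ such that, for $w\ge2$, the family of all permutations of $P$ has a $(C_0\lceil\log w\rceil,1)$-router.

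*Proof.* The Beneš network [Be] is an acyclic digraph with $O(w\log w)$ vertices and arcs that realises every bijection from its inputs to its outputs by vertex-disjoint paths. If $w$ is not a power of two, round up and discard the unused ports. Subdivide every arc. To set the router to $\pi$, delete all vertices outside the paths for $\pi$. Because of the subdivision, exactly those paths remain. ∎

For smaller families, $L$ can be made constant at the cost of a larger $\tau$.

**Lemma 6.** Let $\lambda\ge2$ be even and put $\tau_\lambda=(2\lambda)^{16\lambda}/4$. Every family $\{\pi_j\}$ of at most $2^\lambda$ permutations has a $(10,\tau_\lambda)$-router.

*Proof.* A word in $[16]^\lambda$ agrees in more than $\lambda/2$ positions with at most $2^\lambda16^{\lambda/2}=8^\lambda$ words. So we can greedily choose $2^\lambda$ words that pairwise agree in at most $\lambda/2$ positions.

Replace each letter by its indicator vector. This gives vectors $u_j$ in $U=\mathbb Z_{2\lambda}^{16\lambda}$ with
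$$\langle u_j,u_j\rangle=\lambda,\qquad \langle u_i,u_j\rangle\in\{0,\dots,\lambda/2\}\quad(i\ne j).$$

Besides the ports, the router has unit-capacity vertices $(p,z,1)$ and $(p,z,2)$ for $p\in P$ and $z\in U$. Its arcs, for all $p,z,i$, are
$$\mathrm{in}(p)\to(p,z,1),\qquad (p,z,1)\to(\pi_i(p),z+u_i,2),\qquad (p,z,2)\to\mathrm{out}(p).$$
Its size is $2\tau_\lambda w+2|U|w=10\tau_\lambda w$.

Let $A_j=\{z:\langle u_j,z\rangle\in\{0,\dots,\lambda/2-1\}\}$. The inner product is equidistributed on $\mathbb Z_{2\lambda}$, so $|A_j|=\tau_\lambda$. To set the router to $\pi_j$, keep the vertices with $z\in A_j$ in layer 1 and those with $z\in A_j+u_j$ in layer 2.

Elements of $A_j+u_j$ have inner product with $u_j$ in $\{\lambda,\dots,3\lambda/2-1\}$. For $z\in A_j$ and $i\neq j$, we have $\langle u_j,z+u_i\rangle\in\{0,\dots,\lambda-1\}$. So only middle arcs with $i=j$ survive. They carry $\tau_\lambda$ units from $\mathrm{in}(p)$ to $\mathrm{out}(\pi_j(p))$. ∎

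## 5. From codes to space lower bounds

A **$(w,N,r)$-scheme**, with $r\geq 1$, consists of a set $P$ of size $w$, a map $E:\{0,1\}^N\to\{0,1\}^P$, and permutations $\pi_1,\dots,\pi_N$ of $P$. Each $\pi_j$ must have $r$ designated cycles $O$ such that
$$\bigoplus_{p\in O}E(\mu)_p=\mu_j\qquad\text{for all }\mu\in\{0,1\}^N .$$
Clearly $r\le w$. Also $N\le w$, because $E$ is injective.

To obtain a scheme, it suffices to find, for each $j$, $r$ disjoint sets of positions each with parity $\mu_j$. Then let $\pi_j$ permute each set cyclically and fix all other positions.

**Proposition 7.** Suppose the permutations of a $(w,N,r)$-scheme have an $(L,\tau_0)$-router. If $34L\tau_0w\le k\le n/3$, then
$$S\Big(n,\;k,\;\frac{kr}{68Lw}\Big)\ge\frac{nLN}{12}.$$

*Proof.* Let $\tau$ be the largest multiple of $\tau_0$ with $34L\tau w\le k$. Then $\tau\ge k/(68Lw)$, and scaling gives an $(L,\tau)$-router.

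**The network.** Take two copies of this router, indexed by a parity $\sigma\in\{0,1\}$, with ports $\mathrm{in}(p,\sigma)$ and $\mathrm{out}(p,\sigma)$. Add a source and a sink, each of capacity $r\tau$. Then add the following vertices, each of capacity $\tau$, and the following arcs, for all $p\in P$, $\ell\in[L]$ and $\sigma,\beta\in\{0,1\}$:
$$
\begin{aligned}
&\mathrm{out}(p,\sigma)\to\mathrm{select}(\ell,p,\sigma)\to\mathrm{gate}(\ell,p,\sigma,\beta)\to\mathrm{hold}(p,\sigma\oplus\beta),\\
&\mathrm{hold}(p,\sigma)\to\mathrm{next}(p,\sigma)\to\mathrm{in}(p,\sigma),\\
&\mathrm{source}\to\mathrm{start}(p)\to\mathrm{in}(p,0),\\
&\mathrm{hold}(p,1)\to\mathrm{stop}(p)\to\mathrm{sink}.
\end{aligned}
$$
The inner vertices have total capacity
$$M\le 2L\tau w+(6L+6)\tau w\le16L\tau w.$$
Colour the gates red, leave the hold vertices uncoloured, and colour all other inner vertices blue. No arc goes from red to blue.

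**Red deletions store data.** For a tuple $\boldsymbol\mu=(\mu^1,\dots,\mu^L)$ of $N$-bit messages, let $F(\boldsymbol\mu)$ consist of the vertices $\mathrm{gate}(\ell,p,\sigma,\beta)$ with $\beta\ne E(\mu^\ell)_p$.

**Blue deletions ask for a bit.** For $(\ell,j)\in[L]\times[N]$, choose one *base point* on each designated cycle of $\pi_j$. Let $F'(\ell,j)$ consist of:

- the vertices whose deletion sets both routers to $\pi_j$;
- all $\mathrm{select}(\ell',p,\sigma)$ with $\ell'\ne\ell$;
- $\mathrm{next}(p,0)$ and $\mathrm{next}(p,1)$ for every base point $p$;
- $\mathrm{start}(p)$ and $\mathrm{stop}(p)$ for every other point $p$.

We claim that
$$\varphi\big(F(\boldsymbol\mu)\cup F'(\ell,j)\big)=r\tau\,\mu^\ell_j.\tag{2}$$

After the deletions, a source–sink path must first reach $\mathrm{in}(p_0,0)$ for a base point $p_0$. Whenever it is at $\mathrm{in}(p,\sigma)$, its next hold vertex is forced to be
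$$\mathrm{hold}\big(\pi_j(p),\ \sigma\oplus E(\mu^\ell)_{\pi_j(p)}\big).$$
If $\pi_j(p)$ is not a base point, the path can only continue to the corresponding input port. So it goes once around the cycle of $p_0$, reads each position on that cycle once, and arrives at $\mathrm{hold}(p_0,\mu_j^\ell)$.

If $\mu^\ell_j=0$, this vertex has no surviving out-neighbour, so there is no source–sink path. If $\mu^\ell_j=1$, the route continues to the sink and can carry $\tau$ units. The routes of the $r$ cycles share no inner vertex, so together they saturate the source. This proves (2).

**Encoding a matrix.** Put $b=LN$ and $a=k-M-b$. Since $M+b\le17L\tau w\le k/2$, we have $a\ge k/2$.

Let $T$ be any $a\times b$ binary matrix. Read each row as a tuple $\boldsymbol\mu$, and index the columns by the pairs $(\ell,j)$. Apply Lemma 4 to the corresponding red and blue sets. By (2), we obtain a graph on $2k+2r\tau\le3k$ vertices in which
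$$\kappa\big(x_i,y_{(\ell,j)}\big)=k+r\tau\,T_{i,(\ell,j)} .$$
The gap is $r\tau\ge kr/(68Lw)$.

Take a disjoint union of $\lfloor n/(3k)\rfloor\ge n/(6k)$ such graphs, with independently chosen matrices, and pad with isolated vertices. The names of the query vertices do not depend on the matrices. So the gap queries recover at least $\frac n{6k}\cdot\frac k2\cdot LN=nLN/12$ arbitrary bits. ∎

**Remark.** Each stored bit is recovered by a single query. By the standard one-way lower bound for the Index problem, Proposition 7 therefore also holds, up to a constant factor, for randomized oracles that answer each query correctly with probability $2/3$. The same is then true of Theorem 1(b)–(e).

## 6. Proofs of Theorem 1(b)–(e)

A binary linear code of dimension $N$ has $N$ coordinates whose values can be prescribed arbitrarily and determine the codeword. We use those coordinates as the message bits in Sections 6.1 and 6.2.

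### 6.1 Multiplicity codes: part (b)

**Lemma 8.** Let $m\ge2$, $s=m^2$ and $Q=2^e\ge s$. There is a $(w,N,r)$-scheme with
$$w=eQ^m\binom{s+m-1}{m},\qquad N\ge w/6,\qquad r=\lfloor Q/s\rfloor^{m-1}.$$

*Proof.* Consider the polynomials $f$ over $\mathbb F_Q$ in $m$ variables with total degree less than $s(Q-1)$. The *record* of $f$ at $a\in\mathbb F_Q^m$ lists the coefficients of the monomials of degree less than $s$ in $f(a+Z)$. Write all records in a fixed $\mathbb F_2$-basis. This gives a binary linear code of length $w$.

For a nonzero polynomial of degree $d$, the vanishing multiplicities over $\mathbb F_Q^m$ sum to at most $dQ^{m-1}$ [DKSS]. Here $d<sQ$, so only the zero polynomial has all records zero. Hence $N=e\binom{s(Q-1)+m-1}{m}$. Using $Q\ge 2m$,
$$\frac Nw=\prod_{i=0}^{m-1}\frac{s(Q-1)+i}{Q(s+i)}\ge\Big(1-\frac1Q\Big)^m\Big(1+\frac1m\Big)^{-m}\ge\frac16 .$$

Fix a point $a$ and a direction $v\ne0$, and put $h(T)=f(a+Tv)$. The record at $a+tv$ determines $h$ modulo $(T-t)^s$. Since $\deg h<s(Q-1)$, the records at the $Q-1$ points with $t\ne0$ determine $h$, by the Chinese remainder theorem. The coefficient of $T^i$ in $h$ is $f_i(v)$, where $f_i$ is the homogeneous part of degree $i$ of $f(a+Z)$.

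For $i<s$, the homogeneous polynomial $f_i$ is determined by its values on any grid $\{1\}\times B_2\times\dots\times B_m$ with all $|B_l|=s$. So the record at $a$ is determined by the records on the lines through $a$ with directions in that grid, excluding $a$ itself. Every step is linear. Each bit of the record at $a$ is therefore the parity of a fixed set of bits on these punctured lines.

Choose each $B_l$ from a fixed collection of $\lfloor Q/s\rfloor$ disjoint $s$-subsets of $\mathbb F_Q$. This gives $r$ disjoint grids. Distinct directions with first coordinate $1$ give disjoint punctured lines, so the $r$ recovery sets are disjoint. ∎

*Proof of (b).* Put $\Delta=\sqrt{\log k\log\log k}$ and $m=\lceil\sqrt{\log k/\log\log k}\,\rceil$. Then $m\log m=O(\Delta)$.

In Lemma 8, take the largest power of two $Q\ge s$ for which $34C_0\lceil\log k\rceil\, w\le k$. Such a $Q$ exists for large $k$, because the smallest power of two that is at least $s$ gives $w=2^{O(\Delta)}$.

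Doubling $Q$ multiplies $w$ by at most $2^{m+1}$, so $w\ge k/2^{O(\Delta)}$. Also $Q\le k^{1/m}\le2^\Delta$, which gives
$$w/r\le eQ\,s^m(2s)^{m-1}=2^{O(\Delta)}.$$
Thus $r\ge k/2^{O(\Delta)}$.

Put $L=\lfloor k/(34w)\rfloor$. Then $L\ge C_0\lceil\log w\rceil$, so Lemma 5 supplies an $(L,1)$-router. Proposition 7 applies with gap $kr/(68Lw)\ge r/2$, and gives the lower bound
$$\frac{nLN}{12}\ge\frac n{12}\cdot\frac{k}{68w}\cdot\frac w6=\Omega(kn).\qquad∎$$

### 6.2 Reed–Muller codes: parts (c) and (d)

**Lemma 9.** Let $Q\ge4$ be a power of two, let $m\ge2$, and let $\gamma$ generate $\mathbb F_Q^*$. There is a $(Q^m,N,Q^{m-1})$-scheme on $P=\mathbb F_Q^m$ with $N\ge(Q/m)^m$, in which every permutation has the form $p\mapsto\gamma p+v$.

*Proof.* We have $\sum_{t\in\mathbb F_Q}t^i=0$ for $0\le i\le Q-2$. So every polynomial of total degree at most $Q-2$ sums to zero on every affine line. Distinct such polynomials define distinct functions. The line–point incidence matrix therefore has nullity at least $\binom{Q-2+m}{m}\ge(Q/m)^m$ over $\mathbb F_Q$.

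Rank is unchanged by field extension, so the nullity over $\mathbb F_2$ is the same. Use the binary kernel as the code.

If message bit $j$ is the coordinate $a\in P$, set $\pi_j(p)=a+\gamma(p-a)$. Apart from the fixed point $a$, its cycles are the lines through $a$ with $a$ removed. There are at least $Q^{m-1}$ of them, and each has parity equal to the bit at $a$. ∎

*Proof of (c).* Put
$$\lambda=2\Big\lceil\frac{\log k}{(\log\log k)^2}\Big\rceil,\qquad L=10\Big(\Big\lceil\frac{\log k}{\lambda}\Big\rceil+1\Big).$$
Then $\tau_\lambda=k^{o(1)}$ and $L=O((\log\log k)^2)$.

Let $Q$ be the largest power of two not exceeding $(\log k)^c/(68L)$, so $Q=(\log k)^{c-o(1)}$. Let $m$ be the largest integer with $34L\tau_\lambda Q^m\le k$. Then $w=Q^m=k^{1-o(1)}$ and $2\le m\le\log k=Q^{1/c+o(1)}$. Lemma 9 gives
$$N\ge(Q/m)^m\ge k^{1-1/c-o(1)}.$$

Identify the additive group of $P$ with $\mathbb F_2^{\log w}$. Split its coordinates into at most $\lceil(\log k)/\lambda\rceil$ blocks of at most $\lambda$ bits. Each $\pi_j$ is the fixed map $p\mapsto\gamma p$ followed by one translation in each block. Each of these stages has at most $2^\lambda$ possibilities. Composing the routers of Lemma 6 therefore gives an $(L,\tau_\lambda)$-router.

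Proposition 7 now gives $n\,k^{1-1/c-o(1)}$ bits with gap $k/(68LQ)\ge k/\log^ck$. ∎

*Proof of (d).* Let $Q$ be the largest power of two not exceeding $1/(680\varepsilon)$. Then $Q\ge128$. Apply Lemma 9 with $m=Q/2$. Keep $N=2^{Q/2}$ message bits and fix the others to zero.

Lemma 6 with $\lambda=Q/2$ gives a $(10,\tau_\lambda)$-router. Since $Q\le\log k/(680\log\log k)$,
$$340\,\tau_\lambda w=85\,Q^{8Q+Q/2}\le Q^{9Q}\le k.$$
Proposition 7 gives $\frac56\,n\,2^{Q/2}=n\,2^{\Omega(1/\varepsilon)}$ bits with gap $k/(680Q)\ge\varepsilon k$. ∎

### 6.3 Matching vector codes: part (e)

We use Grolmusz's theorem [Gr] for the modulus $15$. It states that there is $c_1>0$ such that, for all large $h$, there are
$$N=\big\lfloor 2^{c_1\log^2h/\log\log h}\big\rfloor$$
subsets of $[h]$ whose sizes are divisible by $15$ and whose pairwise intersection sizes are not.

*Proof of (e).* Take $h=\lfloor(\log k)/8\rfloor$, and let $v_1,\dots,v_N\in\mathbb Z_{15}^h$ be the incidence vectors of these sets. Each is a nonzero $0/1$ vector and so has order $15$. Let $\gamma$ generate $\mathbb F_{16}^*$. Encode $\mu\in\{0,1\}^N$ by the function
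$$f_\mu(z)=\sum_i\mu_i\gamma^{\langle v_i,z\rangle},\qquad z\in\mathbb Z_{15}^h,$$
writing each value as four bits in a fixed $\mathbb F_2$-basis. The length is $w=4\cdot15^h\le4\sqrt k$.

In $\mathbb F_{16}$, the sum $\sum_{t\in\mathbb Z_{15}}\gamma^{td}$ equals $1$ if $d\equiv0\pmod{15}$, and $0$ otherwise. Hence
$$\sum_{t\in\mathbb Z_{15}}f_\mu(z+tv_j)=\mu_j\,\gamma^{\langle v_j,z\rangle}.$$
So on each coset of the subgroup generated by $v_j$, the bit $\mu_j$ is an $\mathbb F_2$-linear function of the stored bits. That is, it is the parity of a fixed subset of them. The cosets are disjoint, so we have a scheme with $r=15^{h-1}=w/60$.

Apply Lemma 6 with $\lambda=2\lceil\log N\rceil=O((\log\log k)^2)$. Then $\tau_\lambda=k^{o(1)}$, so $340\tau_\lambda w\le k$ for large $k$. Proposition 7 gives $\frac56nN$ bits with gap $k/40800\ge10^{-5}k$. Finally, $N=(\log k)^{\Omega(\log\log k/\log\log\log k)}$. ∎

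## 7. A logarithmic approximation in near-linear space

We first approximate connectivity by the size of a set intersection, and then sample the sets.

Fix an $n$-vertex graph $H$, and write $\Gamma(u)$ for the neighbourhood of $u$. Let $\ell(u,v)$ be the maximum number of vertex-disjoint $\Gamma(u)$–$\Gamma(v)$ paths, allowing one-vertex paths. Then
$$\kappa_H(u,v)\le\ell(u,v)\le2\kappa_H(u,v).\tag{3}$$

For the first inequality, remove the ends of each $u$–$v$ path of length at least two. An edge $uv$ is itself a $\Gamma(u)$–$\Gamma(v)$ path.

For the second, if $u,v$ are nonadjacent, a minimum $u$–$v$ separator meets all $\Gamma(u)$–$\Gamma(v)$ paths. If they are adjacent, use a minimum separator in $H-uv$ together with $u$ and $v$. This set has size $\kappa_H(u,v)+1\le 2\kappa_H(u,v)$.

Following [LPS], define *clusters* recursively. The components of $H$ are the clusters of the first level. For a cluster $X$, choose a smallest set $W_X\subseteq X$ such that every component of $H[X]-W_X$ has at most $|X|/2$ vertices. These components are clusters of the next level. There are at most $d=\lfloor\log n\rfloor+1$ levels. There are at most $n$ clusters, because the sets $W_X$ are disjoint and nonempty.

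Let $a_X(u)$ be the maximum number of disjoint paths in $H[X]$ from $\Gamma(u)\cap X$ to $W_X$. Define
$$\Phi(u,v)=\sum_X\min\{a_X(u),a_X(v)\}.$$

**Lemma 10.** $\kappa_H(u,v)\le\Phi(u,v)\le4d\,\kappa_H(u,v)$.

*Proof.* Take $\ell(u,v)$ disjoint $\Gamma(u)$–$\Gamma(v)$ paths. Assign each to the deepest cluster $X$ that contains it. The path must meet $W_X$, so at most $\min\{a_X(u),a_X(v)\}$ paths are assigned to $X$. Thus $\ell(u,v)\le\Phi(u,v)$.

Conversely, let $\ell_X$ be the maximum number of disjoint $\Gamma(u)$–$\Gamma(v)$ paths inside $H[X]$. By Menger's theorem, there is a partition $X=A\cup Z\cup B$ with no $A$–$B$ edge such that
$$|Z|=\ell_X,\qquad \Gamma(u)\cap X\subseteq A\cup Z,\qquad \Gamma(v)\cap X\subseteq B\cup Z.$$
By symmetry, assume $|A|\le|B|$.

Delete $Z\cup(W_X\cap B)$ from $H[X]$. Each remaining component lies in $A$ or inside a component of $H[X]-W_X$, so it has at most $|X|/2$ vertices. The minimality of $W_X$ gives $|W_X\cap A|\le|Z|$.

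The set $Z\cup(W_X\cap A)$ meets every path in $H[X]$ from $\Gamma(u)$ to $W_X$. Hence $a_X(u)\le2\ell_X$. Clusters of one level are disjoint, so their values $\ell_X$ sum to at most $\ell(u,v)$. Thus $\Phi(u,v)\le2d\,\ell(u,v)$, and (3) completes the proof. ∎

*Proof of Theorem 3.* Let $G$ be the input graph. For each power of two $k\le n$, apply the construction above to a Nagamochi–Ibaraki subgraph $H$ that has at most $kn$ edges and preserves $\min\{\kappa_G,k\}$. Put
$$T_u=\{(X,i):1\le i\le a_X(u)\}.$$
Then $|T_u\cap T_v|=\Phi(u,v)$. Since $a_X(u)\le|\Gamma(u)\cap X|$, we also have $\sum_u|T_u|\le2dkn$.

Sample each pair $(X,i)$ independently with probability $\rho=\min\{1,C_1(\log n)/k\}$, where $C_1$ is a large constant. Store the sampled part of every $T_u$. This is $O(n\log^2n)$ items in expectation, each of $O(\log n)$ bits. Over all values of $k$, the expected size is $O(n\log^4n)$ bits.

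Say that $k$ *passes* for $u,v$ if their stored sets share at least $\rho k/2$ items. By Chernoff and union bounds, the following holds with probability at least $0.9$, for all $u,v,k$ at once: $k$ passes if $\Phi(u,v)\ge k$, and fails if $\Phi(u,v)\le k/4$. By Markov's inequality, we can fix an outcome that has this property and size $O(n\log^4n)$.

On query $u,v$, output the largest passing $k$, or $0$ if none passes. By Lemma 10, every power of two $k\le\kappa_G(u,v)$ passes. Every passing $k$ satisfies $k<4\Phi(u,v)\le16d\,\kappa_G(u,v)$. The output therefore lies between $\kappa_G(u,v)/2$ and $16d\,\kappa_G(u,v)$. ∎

## 8. What remains open

Theorem 1(a) is tight. Theorem 1(b) is tight for $k=\Theta(n)$, and within a factor $O(\log(n/k))$ in general. For constant $\varepsilon$, our bound is $n(\log n)^{\omega(1)}$, and we do not prove a bound of the form $n^{1+\Omega(1)}$. It also remains open whether some large constant approximation factor is achievable with $\tilde O(n)$ bits.
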